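\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bP}{\mathrm{P}}
\newcommand{\bQ}{\mathrm{Q}}
\newcommand{\bK}{\mathrm{K}}
\newcommand{\bI}{\mathrm{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\trel}{\mathrm{t}_{\textsc{rel}}}
\newcommand{\tsep}{\mathrm{t}_{\textsc{sep}}}

\title{Separation cutoff for the Exclusion Process\\ on all transitive graphs}
\author{Claude}
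\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every sequence of growing connected vertex-transitive graphs, the Exclusion Process at positive density exhibits cutoff in separation distance at time $\trel\log N$, with a window of order $\trel$ and a Gumbel profile. Here $N$ is the number of sites and $\trel$ is the relaxation time of one particle. No assumption is made on degree or growth, so tori, hypercubes and expanders are all covered. The result follows from non-asymptotic bounds and a local limit theorem that are valid for arbitrary symmetric rates. The proof uses the strong Rayleigh property, a Lee--Yang argument, and a comparison of Dirichlet forms based on the Octopus Inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and main results}

Let $\bP$ be a symmetric, irreducible stochastic matrix on $[N]=\{1,\ldots,N\}$, and let $\Omega_k$ be the collection of $k$-element subsets of $[N]$. The Exclusion Process with rates $\bP$ is the continuous-time Markov chain $(\cS_t)_{t\ge0}$ on $\Omega_k$ in which a particle at $i$ moves to an empty site $j$ at rate $\bP(i,j)$; see \cite{Liggett}. It is reversible with respect to the uniform law $\pi$. Particles and holes play symmetric roles, so we assume throughout that
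\[
\rho:=\frac kN\in\left(0,\frac12\right].
\]
We are interested in the time needed for \emph{every} configuration to receive nearly its share of probability. This is measured by the \emph{separation distance}
\[
\sep(t):=1-\min_{A,B\in\Omega_k}h_t(A,B),\qquad\text{where}\qquad h_t(A,B):=\frac{\PP_A(\cS_t=B)}{\pi(B)},
\]
and by the separation time $\tsep(\varepsilon):=\min\{t\ge0\colon\sep(t)\le\varepsilon\}$. Separation is the distance that governs strong stationary times \cite{AD,Fill}. A sequence of chains has \emph{separation cutoff} if the first-order asymptotics of $\tsep(\varepsilon)$ do not depend on $\varepsilon\in(0,1)$.

In total variation, cutoff for the Exclusion Process was established by Lacoin on the segment and the cycle \cite{Lacoin,LacoinCircle}. It was recently proved on tori by Chen \cite{Chen}, and under a general heat-kernel condition by Hermon, Kozma and Salez \cite{HKS}; see also \cite{single}. These results do not settle the question in separation. For reversible chains, total variation determines the separation time only up to a factor $2$, and neither type of cutoff implies the other \cite{HLP}. Separation cutoff is known on the complete graph, by reduction to a birth-and-death chain \cite{DSC}, and on the segment, by monotonicity \cite{Lacoin}. As far as we know, it was open on the cycle and in every higher dimension.

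Our estimates involve two statistics of a single particle. The first is the spectral gap $\gamma=1/\trel$, the smallest positive eigenvalue of $\bI-\bP$. The second records how spread out a corresponding eigenvector can be:
\begin{equation}\label{def:alpha}
\alpha:=\max\left\{\frac{\|\phi\|_1^2}{N\|\phi\|_2^2}\colon\phi\in\dR^N\setminus\{0\},\ (\bI-\bP)\phi=\gamma\phi\right\}\in(0,1].
\end{equation}

\begin{theorem}[Separation cutoff]\label{th:main}
There is a universal constant $C<\infty$ such that, for all $N,k,\bP$ and $t\ge0$,
\begin{equation}\label{main}
1-C\exp\left(-\frac{\alpha^2\rho^4}{C}\,Ne^{-\gamma t}\right)\ \le\ \sep(t)\ \le\ \rho^{-C}Ne^{-\gamma t}.
\end{equation}
In particular, along any sequence with $N\to\infty$ and $\alpha\rho=N^{-o(1)}$,
\[
\forall\varepsilon\in(0,1),\qquad\frac{\tsep(\varepsilon)}{\trel\log N}\longrightarrow1.
\]
If $\alpha\rho$ is bounded away from $0$, then $\tsep(\varepsilon)=\trel\log N+O_\varepsilon(\trel)$.
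\end{theorem}

Inside the window, we can identify all transition probabilities. Define
\[
\Phi_t(A,B):=\frac1{\rho(1-\rho)}\sum_{i\in A}\sum_{j\in B}\left(\bP_t(i,j)-\frac1N\right),\qquad
\beta:=-\min_{A,B\in\Omega_k}\Phi_{\trel\log N}(A,B),
\]
where $\bP_t:=e^{-t(\bI-\bP)}$ is the heat kernel of one particle.

\begin{theorem}[Local limit theorem and Gumbel profile]\label{th:profile}
Consider any sequence of triples $(N,k,\bP)$ with $N\to\infty$ and $\liminf\rho>0$. Fix $s\in\dR$ and set $t=\trel(\log N+s)$. Then
\begin{equation}\label{LLT}
\max_{A,B\in\Omega_k}\left|h_t(A,B)-e^{\Phi_t(A,B)}\right|\longrightarrow0,
\end{equation}
and
\begin{equation}\label{gumbel}
\sep(t)=1-\exp\left(-\beta e^{-s}\right)+o(1).
\end{equation}
Moreover $\beta\in[0,1]$, and $\liminf\beta>0$ as soon as $\liminf\alpha>0$.
\end{theorem}

We make four comments on these statements.
\begin{enumerate}
\item The main point is the lower bound in (\ref{main}). It applies up to \emph{twice} the time reached by Wilson's method \cite{Wilson}, when the total-variation distance is already polynomially small. It also holds far to the left of the window: if $\alpha\rho$ is bounded below and $\delta\in(0,1)$ is fixed, then at time $(1-\delta)\trel\log N$ some transition has probability at most $e^{-\Omega(N^\delta)}$ times its equilibrium value.
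\item In (\ref{gumbel}), the geometry only shifts the Gumbel curve, through the one-particle quantity $\beta$. We refer to \cite{DSC,FN} for separation profiles of other chains.
\item Separation decreases under projection. Hence the lower bound in (\ref{main}), with $k=\lfloor N/2\rfloor$, also holds for the Interchange Process with rates $\bP$.
\item When $\alpha$ or $\rho$ is polynomially small, the two bounds in (\ref{main}) do not match. We do not determine the separation time in that case.
\end{enumerate}

\subsection{Examples}

Suppose that $\bP$ is \emph{transitive}, meaning that it is invariant under a transitive group of permutations of $[N]$. Let $\phi$ be a standard Gaussian vector in the eigenspace appearing in (\ref{def:alpha}), and let $q$ be the dimension of that space. By transitivity, each $\phi(i)$ has variance $q/N$. Thus $\EE\|\phi\|_1=\sqrt{2qN/\pi}$ and $\EE\|\phi\|_2\le\sqrt q$, which forces $\alpha\ge2/\pi$.

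\begin{corollary}[Transitive graphs]\label{co:transitive}
For every sequence of transitive rates with $N\to\infty$ and $\rho=N^{-o(1)}$, the Exclusion Process has separation cutoff at time $\trel\log N$. If $\liminf\rho>0$, then (\ref{gumbel}) holds with $\beta$ bounded away from $0$.
\end{corollary}

The constant $\beta$ is often explicit. Let $\mathrm E$ be the orthogonal projection onto the above eigenspace. If all other positive eigenvalues of $\bI-\bP$ exceed $3\gamma/2$, then
\[
\Phi_{\trel\log N}(A,B)=\frac{\langle\one_A,\mathrm E\one_B\rangle}{N\rho(1-\rho)}+O(N^{-1/2}).
\]
On the torus $\dZ_n^d$, translation by $(\lfloor n/2\rfloor,\ldots,\lfloor n/2\rfloor)$ acts on the range of $\mathrm E$ as $-\bI+o(1)$. By Cauchy--Schwarz, the minimum is therefore asymptotically attained by maximizing $\|\mathrm E\one_A\|_2$ and letting $B$ be the translate of $A$. On the hypercube at density $1/2$, two opposite faces achieve the extreme value $\beta=1$.

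\begin{corollary}[Tori and hypercubes]
For simple random walk rates on $\dZ_n^d$, with $d$ fixed and $\rho\to\rho_\star\in(0,1/2]$, formula (\ref{gumbel}) holds with
\[
\trel=\frac{d}{1-\cos(2\pi/n)},\qquad
\beta\longrightarrow\frac2{\rho_\star(1-\rho_\star)}\sup_{\substack{U\subseteq[0,1]^d\\ \mathrm{vol}(U)=\rho_\star}}\ \sum_{a=1}^d\left|\int_Ue^{2\pi\mathrm ix_a}\,dx\right|^2.
\]
For simple random walk rates on $\{0,1\}^n$ with $k=2^{n-1}$,
\[
\sep\left(\frac n2(n\log2+s)\right)\longrightarrow1-\exp\left(-e^{-s}\right).
\]
\end{corollary}

Symmetry is not essential, since any unit eigenvector $\phi$ in (\ref{def:alpha}) gives $\alpha\ge1/(N\|\phi\|_\infty^2)$. In particular, a bound $N\max_i\bP_{\trel}(i,i)\le M$ implies $\alpha\ge1/(eM)$, so all the geometries of \cite{HKS} are included. For random regular graphs of fixed degree at least $3$, eigenvector delocalization \cite{HY} gives $\alpha=N^{-o(1)}$ with high probability, and hence separation cutoff.

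\subsection{Proof outline}

Let $\eta_i$ be the indicator that $i\in\cS_t$. Both halves of Theorem \ref{th:main} come from the polynomial
\begin{equation}\label{def:Psi}
\Psi_t(z):=\sum_{S\subseteq[N]}z^{|S|}\left(\EE_A\prod_{i\in S}(\eta_i-\rho)\right)^2.
\end{equation}
In Section \ref{sec:two}, we bound the means and covariances of the $\eta_i$ in Euclidean norm. In Section \ref{sec:SR}, we show that for a strongly Rayleigh measure, these two norms control the correlations of all orders. Since the law of $\cS_t$ is strongly Rayleigh \cite{BBL}, we obtain $\log\Psi_t(1/16)=O(1+Ne^{-2\gamma t})$.

For the lower bound, proved in Section \ref{sec:LB}, we evaluate $\Psi_t$ at a \emph{negative} point. By reversibility, $\Psi_t(z)$ is the expectation of a positive function of $\cS_{2t}$, so a small value certifies a large separation at time $2t$. The series (\ref{def:Psi}) is then alternating, with exponentially large terms. We control the cancellations by observing that $\Psi_t$ has no zeros in a fixed disc, so that its logarithm is dominated by its linear term near the origin.

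For the upper bound, proved in Section \ref{sec:UB}, we run the dynamics a little longer, so as to damp correlations of order $\ell$ by a factor exponentially small in $\ell$. This rests on the dynamical comparison principle of Hermon, Kozma and Salez \cite{HKS}, through a consequence due to Alon \cite{Alon}. In Section \ref{sec:profile}, we show that correlations of any fixed order factorize inside the window, which gives Theorem \ref{th:profile}.

\section{Proofs}

All norms and inner products are taken with respect to counting measure. We write $\|\cdot\|$ for the Euclidean norm, which for matrices is the Hilbert--Schmidt norm. The matrix with all entries equal to $1/N$ is denoted by $\bK$.

We use the stirring construction. Let $(\sigma_t)_{t\ge0}$ be the Interchange Process: it starts from the identity and is multiplied on the left by the transposition $\tau_{ij}$ at rate $\bP(i,j)$, for each pair $i<j$. Then $\cS_t=\sigma_t(A)$ is an Exclusion Process started from $A$, and $\sigma_t^{-1}$ has the same law as $\sigma_t$. For $f\colon[N]^\ell\to\dR$, set
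\[
T_tf(x_1,\ldots,x_\ell):=\EE\left[f(\sigma_t(x_1),\ldots,\sigma_t(x_\ell))\right].
\]
Given the initial state $A$, we define
\[
m_t(i):=\PP(i\in\cS_t)-\rho,\qquad D_t(i,j):=-\Cov\left(\one_{i\in\cS_t},\one_{j\in\cS_t}\right)\one_{i\ne j}.
\]
Thus $m_t=\bP_t(\one_A-\rho)$, and
\begin{equation}\label{L2}
\|m_t\|^2\le Ne^{-2\gamma t}.
\end{equation}

\subsection{Two-point correlations}\label{sec:two}

We start from the identity behind Liggett's correlation inequality \cite[Chapter VIII]{Liggett}. Given $f\in\dR^N$, let $f_t:=\bP_tf$ and $\Gamma_t(x,y):=\bP(x,y)[f_t(x)-f_t(y)]^2$. Off the diagonal, the derivative of $u\mapsto T_{t-u}(f_u\otimes f_u)$ equals $T_{t-u}\Gamma_u$. Hence
\begin{equation}\label{duhamel}
\forall i\ne j,\qquad f_t(i)f_t(j)-T_t(f\otimes f)(i,j)=\int_0^tT_{t-u}\Gamma_u(i,j)\,du\ \ge\ 0.
\end{equation}
The next result says that covariances relax at a faster exponential rate than the one in (\ref{L2}).

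\begin{proposition}[Decay of covariances]\label{pr:cov}
For any initial state and any $t\ge0$,
\[
\|m_t\|_4^4\le4Ne^{-3\gamma t}\qquad\text{and}\qquad\|D_t\|\le4+46\sqrt N\,e^{-3\gamma t/2}.
\]
\end{proposition}

\begin{proof}
The inequality $(a-b)(a^3-b^3)\ge\frac34(a^2-b^2)^2$ and the Poincar\'e inequality give
\[
\frac d{dt}\|m_t\|_4^4=-4\langle m_t^3,(\bI-\bP)m_t\rangle\le-3\langle m_t^2,(\bI-\bP)m_t^2\rangle\le-3\gamma\left(\|m_t\|_4^4-\frac{\|m_t\|^4}N\right).
\]
By (\ref{L2}), the derivative of $e^{3\gamma t}\|m_t\|_4^4$ is at most $3\gamma Ne^{-\gamma t}$. This proves the first claim.

For the second, take $f=m_0$ in (\ref{duhamel}), so that the left-hand side is $D_t(i,j)$. Fix $u\le t$, and write $p_x:=\bP_{t-u}(x,\cdot)$ and $g_u(x):=\sum_y\Gamma_u(x,y)$. Applying (\ref{duhamel}) again, now to the indicator of a pair $\{x,y\}$, we find for $i\ne j$ that
\[
T_{t-u}\Gamma_u(i,j)\le\sum_{x<y}\Gamma_u(x,y)\,(p_x+p_y)(i)\,(p_x+p_y)(j).
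\]
Viewed as a matrix indexed by all pairs $(i,j)$, the right-hand side is positive semi-definite. As a quadratic form, it is at most $2\,\bP_{t-u}\diag(g_u)\bP_{t-u}$. The Hilbert--Schmidt norm is monotone for the entrywise order on non-negative matrices, and for the order of quadratic forms on positive semi-definite ones. Therefore
\begin{equation}\label{DSigma}
\|D_t\|\le2\|\Sigma_{0,t}\|,\qquad\text{where}\qquad\Sigma_{a,b}:=\int_a^b\bP_{b-u}\diag(g_u)\bP_{b-u}\,du.
\end{equation}
The matrix $\Sigma_{a,b}$ has non-negative entries. Since $\frac d{du}\bP_{b-u}(m_u^2)=-\bP_{b-u}g_u$, its vector of row sums is $\bP_{b-a}(m_a^2)-m_b^2$. It follows that
\[
\|\Sigma_{a,b}\|\le\|\bP_{b-a}(m_a^2)\|\le\|m_a\|_4^2\qquad\text{and}\qquad\|\Sigma_{0,t}\bK\|=\|\bK\Sigma_{0,t}\|\le1.
\]
Now cut $[0,t]$ into the intervals $[a_j,b_j]$, where $b_j=t-j\trel$ and $a_j=\max(0,b_j-\trel)$ for integers $0\le j<\gamma t$. Then
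\[
(\bI-\bK)\Sigma_{0,t}(\bI-\bK)=\sum_j(\bP_{j\trel}-\bK)\,\Sigma_{a_j,b_j}\,(\bP_{j\trel}-\bK).
\]
The operator norm of $\bP_{j\trel}-\bK$ is $e^{-j}$, so the first claim yields
\[
\|\Sigma_{0,t}\|\le2+\sum_{j\ge0}e^{-2j}\,2\sqrt N\,e^{-\frac32(\gamma t-j-1)}\le2+23\sqrt N\,e^{-3\gamma t/2}.
\]
Combining this with (\ref{DSigma}) finishes the proof.
\end{proof}

\subsection{The strong Rayleigh property}\label{sec:SR}

A probability measure $\mu$ on $\Omega_k$ is \emph{strongly Rayleigh} if the polynomial $g(z)=\sum_B\mu(B)\prod_{i\in B}z_i$ does not vanish when all the $z_i$ have positive imaginary part. We need the following facts, due to Borcea, Br\"and\'en and Liggett \cite{BBL} and, for (c), to Br\"and\'en \cite{Branden}.
\begin{enumerate}
\item[(a)] Starting from any deterministic state, the law of $\cS_t$ is strongly Rayleigh.
\item[(b)] The property is preserved when $\mu$ is reweighted by a positive function of one occupation variable.
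\item[(c)] It implies that $\partial_ig\,\partial_jg-g\,\partial_i\partial_jg\ge0$ on the whole of $\dR^N$, for all $i\ne j$.
\item[(d)] It implies that $w\mapsto\sum_B\mu(B)w^{|A\cap B|}$ has only real roots, for all $A\subseteq[N]$.
\end{enumerate}

Let $\eta_1,\ldots,\eta_N$ be the occupation variables under such a measure, and set $D_{ij}:=-\Cov(\eta_i,\eta_j)\one_{i\ne j}$. By (c), and because $\sum_j\eta_j$ is constant,
\begin{equation}\label{rows}
D_{ij}\ge0\qquad\text{and}\qquad\sum_jD_{ij}=\mathrm{Var}(\eta_i)\le\frac14.
\end{equation}
Fix distinct sites $v,i,j$, and let $\kappa_{vij}$ be the expected product of the three centered occupation variables. For $w\in\dR$, consider the possibly signed measure with density $1+w(\eta_v-\EE\eta_v)$ with respect to $\mu$. Under this measure, the quantities $\EE\eta_i$ and $D_{ij}$ become
\begin{equation}\label{tilt}
\EE\eta_i-wD_{vi}\qquad\text{and}\qquad D_{ij}-w\kappa_{vij}+w^2D_{vi}D_{vj}.
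\end{equation}
For all $w$ but at most one, the density is proportional to $y^{\eta_v}$ for some real $y$. By (c) and continuity, the quadratic polynomial in (\ref{tilt}) is thus non-negative on $\dR$, which gives
\begin{equation}\label{third}
\kappa_{vij}^2\le4D_{ij}D_{vi}D_{vj}.
\end{equation}

This inequality lets us close an induction in which the coordinates are tilted one at a time. The procedure is in the spirit of localization schemes \cite{CE}. For an earlier use of negative dependence to bound an $L^2$ distance, in the model with reservoirs, see \cite{Salez}.

\begin{proposition}[Two moments control all correlations]\label{pr:SR}
Let $\mu$ be a strongly Rayleigh measure on $\Omega_k$, let $a\in[0,1]^N$, and set $m_i:=\EE\eta_i-a_i$. Then
\[
\sum_{S\subseteq[N]}16^{-|S|}\left(\EE\prod_{i\in S}(\eta_i-a_i)\right)^2\le\exp\left(\|m\|^2+\|D\|^2\right).
\]
\end{proposition}

\begin{proof}
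For $I\subseteq[N]$, let $F_I(\mu)$ be the sum on the left restricted to $S\subseteq I$, and define
\[
c_v:=\sum_{i\in I}D_{vi}^2,\qquad q_v:=m_v^2+c_v,\qquad V_I(\mu):=\sum_{v\in I}q_v.
\]
We prove by induction on $|I|$ that $F_I(\mu)\le e^{V_I(\mu)}$ for all strongly Rayleigh $\mu$. The case $I=\emptyset$ is trivial.

Given $v\in I$ and $z=\pm\frac14$, let $\mu^z$ have density $(1+z(\eta_v-a_v))/(1+zm_v)$ with respect to $\mu$. It is strongly Rayleigh by (b). Expanding the squares shows that
\begin{equation}\label{recursion}
F_I(\mu)=\frac12\sum_{z=\pm1/4}(1+zm_v)^2F_{I\setminus v}(\mu^z).
\end{equation}
The means and covariances of $\mu^z$ are given by (\ref{tilt}) with $w=z/(1+zm_v)$. Note that $|w|\le1/3$ and $|w-z|\le|m_v|/12$. By (\ref{third}), the square of the new value of $D_{ij}$ is at most
\[
D_{ij}^2-2wD_{ij}\kappa_{vij}+10w^2D_{ij}D_{vi}D_{vj}+2w^4D_{vi}^2D_{vj}^2.
\]
By (\ref{rows}), the restriction of $D$ to $I\times I$ has operator norm at most $1/4$, and $c_v\le1/16$. The last two terms therefore sum to at most $3w^2c_v$ over $i,j\in I\setminus v$. Adding the contribution of the means, we obtain
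\begin{equation}\label{increment}
V_{I\setminus v}(\mu^z)-V_I(\mu)\le-m_v^2-2c_v+4w^2c_v-2wY_v\le-q_v-2wY_v,
\end{equation}
where
\[
Y_v:=\sum_{i\in I}D_{vi}m_i+\sum_{\substack{i,j\in I\setminus v\\ i\ne j}}D_{ij}\kappa_{vij}.
\]

It remains to choose $v$. We have $|\kappa_{vij}|\le\sqrt{D_{ij}}\,(D_{vi}+D_{vj})$ by (\ref{third}), and $\sum_{j\in I}D_{ij}^{3/2}\le\frac12\sqrt{c_i}$ by (\ref{rows}) and Cauchy--Schwarz. Hence
\[
|Y_v|\le\sum_{i\in I}D_{vi}\left(|m_i|+\sqrt{c_i}\right),\qquad\text{so that}\qquad\sum_{v\in I}Y_v^2\le\frac18\sum_{v\in I}q_v.
\]
In particular, some $v\in I$ satisfies $Y_v^2\le q_v$. For this choice, (\ref{recursion}), (\ref{increment}) and the induction hypothesis give
\begin{align*}
F_I(\mu)&\le e^{V_I(\mu)-q_v}\cdot\frac12\sum_{z=\pm1/4}e^{2zm_v-2wY_v}\\
&\le e^{V_I(\mu)-q_v+q_v/6}\cosh\left(\frac{m_v-Y_v}2\right).
\end{align*}
The last factor is at most $e^{(m_v-Y_v)^2/8}\le e^{q_v/2}$, and the induction is complete.
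\end{proof}

We apply this to the law of $\cS_t$ with $a_i=\rho$. Together with (\ref{L2}) and Proposition \ref{pr:cov}, it shows that the polynomial (\ref{def:Psi}) satisfies, for every initial state,
\begin{equation}\label{Psibound}
\log\Psi_t\left(\frac1{16}\right)\le V_t:=C_0\left(1+Ne^{-2\gamma t}\right),\qquad\text{with }C_0=5000.
\end{equation}

\subsection{The Lee--Yang argument}\label{sec:LB}

Bounding the Taylor coefficients of a logarithm by means of a zero-free region is a classical device; see for instance \cite{LPRS}. Here it turns the upper bound (\ref{Psibound}) at a positive point into exponential smallness at a negative one.

\begin{proposition}[Lower bound on separation]\label{pr:LB}
The first inequality in (\ref{main}) holds for some universal constant $C$.
\end{proposition}

\begin{proof}
Fix $A\in\Omega_k$ and introduce the kernel
\[
G_z(B,B'):=\prod_{i=1}^N\Big(1+z(\one_B(i)-\rho)(\one_{B'}(i)-\rho)\Big).
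\]
Let $\sigma_t'$ be an independent copy of $\sigma_t$. Expanding the product gives $\Psi_t(z)=\EE\,G_z(\sigma_tA,\sigma_t'A)$. The kernel is invariant under simultaneous permutations of its two arguments, and $\sigma_t^{-1}\sigma_t'$ has the law of $\sigma_{2t}$. Thus
\begin{equation}\label{replica}
\Psi_t(z)=\EE_A\left[G_z(A,\cS_{2t})\right].
\end{equation}
For real $z\in(-1,1)$ the kernel is positive, so
\begin{equation}\label{test}
1-\sep(2t)\le\frac{\Psi_t(z)}{\Psi_\infty(z)},\qquad\text{where}\qquad\Psi_\infty:=\lim_{t\to\infty}\Psi_t.
\end{equation}

Next, write $b_1=1+z(1-\rho)^2$, $b_2=1-z\rho(1-\rho)$ and $b_3=1+z\rho^2$. Then (\ref{replica}) reads
\[
\Psi_t(z)=b_2^{2k}\,b_3^{N-2k}\ \EE_A\left[\left(b_1b_3/b_2^2\right)^{|A\cap\cS_{2t}|}\right].
\]
By (a) and (d), the generating polynomial of $|A\cap\cS_{2t}|$ has all its roots in $(-\infty,0]$. When $|z|\le1/16$, each $b_i$ is within $1/16$ of $1$, so $b_1b_3/b_2^2$ avoids that half-line. Hence $\Psi_t$ has no zeros in this disc, and we may expand
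\[
\log\Psi_t(z)=\|m_t\|^2z+\sum_{j\ge2}\theta_jz^j.
\]
Since $\Psi_t$ has non-negative coefficients, (\ref{Psibound}) shows that the real part of this function is at most $V_t$ on the disc. Carath\'eodory's coefficient inequality then gives $|\theta_j|\le2V_t16^j$. Consequently,
\begin{equation}\label{taylor}
\forall x\in\left[0,\frac12\right],\qquad\left|\log\Psi_t\left(-\frac x{16}\right)+\frac{x\|m_t\|^2}{16}\right|\le4V_tx^2.
\end{equation}
Letting $t\to\infty$ shows in particular that $\Psi_\infty(-x/16)\ge e^{-C_0}$.

Finally, we choose the initial state as in Wilson's method \cite{Wilson,HKS}. Let $\phi$ be a unit vector achieving (\ref{def:alpha}), and let $A$ index its $k$ largest entries. The sum of the $j$ largest entries is a concave function of $j$ which vanishes at $0$ and $N$ and has maximum $\|\phi\|_1/2$. As $k\le N/2$, this implies $\langle\phi,\one_A\rangle\ge\rho\|\phi\|_1/2$. Setting $R:=Ne^{-2\gamma t}$, we get
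\[
\|m_t\|^2\ge\langle\phi,m_t\rangle^2\ge\frac{\alpha\rho^2R}4.
\]
If $R\ge1$, then $V_t\le2C_0R$. In that case (\ref{test}) and (\ref{taylor}), with $x=\alpha\rho^2/(2^{10}C_0)$, yield
\[
1-\sep(2t)\le\exp\left(C_0-\frac{\alpha^2\rho^4R}{2^{17}C_0}\right).
\]
If $R<1$, the same inequality is trivial.
\end{proof}

\subsection{Fourier analysis and comparison}\label{sec:UB}

Call a tuple in $[N]^\ell$ \emph{proper} if its entries are distinct. Let $\cH_\ell$ be the space of functions on $[N]^\ell$ that are supported on proper tuples and sum to zero in each coordinate, and let $\Pi_\ell$ be the orthogonal projection onto it. This space is invariant under permutations of $[N]$, so $\Pi_\ell$ commutes with $T_t$. We will repeatedly use the following consequence of the definition:
\begin{quote}
$(\star)$\quad If $f$ agrees on proper tuples with a function that does not depend on one of the coordinates, then $\Pi_\ell f=0$.
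\end{quote}
For $\mu\colon\Omega_k\to\dR$, define $r_\ell^\mu(x):=\sum_{B\supseteq\{x_1,\ldots,x_\ell\}}\mu(B)$ if $x$ is proper, and $r_\ell^\mu(x):=0$ otherwise. Parseval's identity on $\Omega_k$ takes the form
\begin{equation}\label{parseval}
\langle\mu,\nu\rangle=\sum_{\ell=0}^k\frac{\langle\Pi_\ell r_\ell^\mu,\Pi_\ell r_\ell^\nu\rangle}{\ell!\binom{N-2\ell}{k-\ell}}.
\end{equation}
This is a restatement of the classical decomposition of $\dR^{\Omega_k}$; see \cite{DS}, or \cite[Section 2.4]{HKS}. Namely, regard a symmetric element $f$ of $\cH_\ell$ as a function on $\Omega_\ell$, and lift it to $B\mapsto\sum_{S\subseteq B,|S|=\ell}f(S)$. The lift multiplies squared norms by $\binom{N-2\ell}{k-\ell}$, and its images for $\ell=0,\ldots,k$ are orthogonal and span $\dR^{\Omega_k}$.

Write $r^A_{\ell,t}$ for $r_\ell^\mu$ when $\mu$ is the law of $\cS_t$ started from $A$, so that $r^A_{\ell,t+u}=T_ur^A_{\ell,t}$. By reversibility and (\ref{parseval}),
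\begin{equation}\label{expansion}
h_{2t}(A,B)=1+\sum_{\ell=1}^k\frac{\omega_\ell}{\ell!}\left\langle\Pi_\ell r^A_{\ell,t},\Pi_\ell r^B_{\ell,t}\right\rangle,\qquad\omega_\ell:=\frac{(N)_{2\ell}}{(k)_\ell(N-k)_\ell}\le\left(\frac{2e^2}\rho\right)^\ell.
\end{equation}
Here $(n)_\ell=n!/(n-\ell)!$, and we used $(n)_\ell\ge(n/e)^\ell$.

The next estimate is due to Alon \cite{Alon}. We include his short argument in our notation.

\begin{lemma}[Damping of high orders]\label{lm:gap}
If $1\le\ell\le N/2$ and $f\in\cH_\ell$, then $\|T_uf\|\le e^{-\ell\gamma u/9}\|f\|$ for all $u\ge0$.
\end{lemma}

\begin{proof}
The Dirichlet form of $(T_u)$ is $\cE_\bP(f)=\frac12\sum_{i<j}\bP(i,j)\|f\circ\tau_{ij}-f\|^2$. The dynamical comparison principle \cite[Proposition 3]{HKS}, a consequence of the Octopus Inequality \cite{CLR}, states that $\cE_{\bP_t}\le t\,\cE_\bP$ for all $t\ge0$. It is proved for the Interchange Process, and passes to proper tuples by projection.

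Take $t=\trel\log8$ and $\bQ=\bP_t$, and let $\bQ^{(a)}$ denote the action of $\bQ$ on the $a$-th coordinate. Discarding from $\cE_\bQ$ the moves that exchange two entries of a tuple, we obtain
\[
\cE_\bQ(f)\ge\sum_{a=1}^\ell\langle f,(\bI-\bQ^{(a)})f\rangle-\sum_xf(x)^2\sum_{a\ne b}\bQ(x_a,x_b).
\]
The first sum is at least $\frac78\ell\|f\|^2$, because $f$ is centered in each coordinate. In the second, for a proper tuple with underlying set $S$,
\[
\sum_{a\ne b}\bQ(x_a,x_b)\le\langle\one_S,\bQ\one_S\rangle\le\frac{\ell^2}N+\frac\ell8\le\frac{5\ell}8.
\]
Thus $t\,\cE_\bP(f)\ge\ell\|f\|^2/4$, and it remains to note that $4\log8\le9$.
\end{proof}

By $(\star)$, the projection $\Pi_\ell r^A_{\ell,t}$ does not change if each $\eta_i$ is replaced by $\eta_i-\rho$ in the definition of $r^A_{\ell,t}$. Hence (\ref{Psibound}) gives $\|\Pi_\ell r^A_{\ell,t}\|^2\le\ell!\,16^\ell e^{V_t}$. With Lemma \ref{lm:gap}, we conclude that for all $t,u\ge0$ and $1\le\ell\le k$,
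\begin{equation}\label{tail}
\frac{\omega_\ell}{\ell!}\left\|\Pi_\ell r^A_{\ell,t+u}\right\|^2\le e^{V_t}\left(\frac{240}\rho\,e^{-2\gamma u/9}\right)^\ell.
\end{equation}

\begin{proposition}[Upper bound on separation]\label{pr:UB}
The second inequality in (\ref{main}) holds for some universal constant $C$.
\end{proposition}

\begin{proof}
Set $\chi(t):=\max_Ah_{2t}(A,A)-1$, the worst-case $\chi^2$-divergence at time $t$. By reversibility and Cauchy--Schwarz, $\sep(2t)\le\chi(t)$.

Let $t_0=\frac12\trel\log N$, so that $V_{t_0}=2C_0$, and let $u=\frac C2\trel\log(1/\rho)$. Since $\rho\le1/2$, a universal choice of $C$ makes the bracket in (\ref{tail}) at most $\frac12e^{-2C_0}$. Then (\ref{expansion}) gives $\chi(t_0+u)\le1$. The Exclusion Process has spectral gap $\gamma$, by the theorem of Caputo, Liggett and Richthammer \cite{CLR}. For $t\ge t_0+u$, we therefore have
\[
\sep(2t)\le e^{-2\gamma(t-t_0-u)}=\rho^{-C}Ne^{-2\gamma t}.
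\]
For smaller $t$, the right-hand side exceeds $1$.
\end{proof}

Propositions \ref{pr:LB} and \ref{pr:UB} prove (\ref{main}), and the rest of Theorem \ref{th:main} follows by solving for $t$.

\subsection{Limit profile}\label{sec:profile}

To prove Theorem \ref{th:profile}, we pass to the limit in (\ref{expansion}) term by term. This requires two lemmas about spread-out vectors.

\begin{lemma}[Decoupling]\label{lm:decoupling}
For any $m\in\dR^N$, $f\colon[N]^j\to\dR$ and $u\ge0$,
\[
\left\|T_u(m\otimes f)-(\bP_um)\otimes(T_uf)\right\|^2\le\sqrt2\,\|m\|_4^2\,\|f\|^2.
\]
\end{lemma}

\begin{proof}
Let $Z:=m\circ\sigma_u-\bP_um$, and let primes denote independent copies. The left-hand side equals
\[
\EE\left[\langle Z,Z'\rangle\,\langle f\circ\sigma_u,f\circ\sigma_u'\rangle\right]\le\|f\|^2\sqrt{\EE\langle Z,Z'\rangle^2}=\|f\|^2\,\|\Lambda\|,
\]
where $\Lambda$ is the covariance matrix of $Z$. Its off-diagonal entries are non-positive by (\ref{duhamel}), and its rows sum to zero because $\sum_iZ_i=0$. Thus $\|\Lambda\|^2\le2\sum_i\Lambda_{ii}^2$. Since $\Lambda_{ii}\le\bP_u(m^2)(i)$, this is at most $2\|m\|_4^4$.
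\end{proof}

\begin{lemma}[Projection of a tensor power]\label{lm:tensor}
Fix $\ell\ge1$ and let $N\to\infty$. If $m\in\dR^N$ satisfies $\sum_im(i)=0$, $\|m\|=O(1)$ and $\|m\|_4=o(1)$, then $\|\Pi_\ell m^{\otimes\ell}-m^{\otimes\ell}\|=o(1)$.
\end{lemma}

\begin{proof}
Apply (\ref{parseval}) with $k=\ell$ and $\mu(S)=\nu(S)=\prod_{i\in S}m(i)$. The function $r_\ell^\mu$ is the restriction of $m^{\otimes\ell}$ to proper tuples. For $\ell\ge2$, the omitted part has squared norm at most $\binom\ell2\|m\|_4^4\|m\|^{2\ell-4}=o(1)$.

For $j<\ell$ and $x$ proper, $r_j^\mu(x)$ is $m^{\otimes j}(x)$ times the elementary symmetric polynomial of degree $\ell-j$ in the numbers $(m(i))_{i\notin x}$. Their sum is at most $j\|m\|$ in absolute value, and their power sum of order $p\ge2$ is at most $\|m\|^p$ in absolute value. By Newton's identities, $\|r_j^\mu\|=O(1)$. The terms with $j<\ell$ in (\ref{parseval}) are therefore $O(1/N)$, which leaves
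\[
\|r_\ell^\mu\|^2=\ell!\,\|\mu\|^2=\|\Pi_\ell r_\ell^\mu\|^2+O(1/N).\qedhere
\]
\end{proof}

\begin{proposition}[Factorization]\label{pr:factor}
In the regime of Theorem \ref{th:profile}, let $t=\frac12\trel(\log N+s)$. For each fixed $\ell\ge1$, uniformly in the initial state $A$,
\[
\left\|\Pi_\ell r^A_{\ell,t}-m_t^{\otimes\ell}\right\|\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Fix $R>0$, and set $u=R\,\trel$ and $t'=t-u$. By (\ref{L2}) and Proposition \ref{pr:cov},
\begin{equation}\label{earlier}
\|m_{t'}\|^2\le e^{2R-s},\qquad\|m_{t'}\|_4=o(1),\qquad\|D_{t'}\|\le4+o(1).
\end{equation}
For a proper $j$-tuple $x$, let $v_j(x)$ be the expected product of the centered occupation variables at $x_1,\ldots,x_j$ at time $t'$. Set $v_j(x)=0$ for other tuples. Proposition \ref{pr:SR} with $a_i=\PP(i\in\cS_{t'})$ shows that, for $N$ large,
\begin{equation}\label{vbound}
\|v_j\|^2\le j!\,16^je^{25}.
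\end{equation}
It is essential that this bound does not depend on $R$.

Write each $\eta_i$ as $\rho+m_{t'}(i)+(\eta_i-\EE\eta_i)$ and expand the product defining $r^A_{\ell,t'}$. By $(\star)$, the terms containing a factor $\rho$ are annihilated by $\Pi_\ell$. Hence
\[
\Pi_\ell r^A_{\ell,t'}=\Pi_\ell\sum_{I\subseteq[\ell]}m_{t'}^{\otimes I^c}\otimes v_I,
\]
where $v_I$ is $v_{|I|}$ applied to the coordinates in $I$, and $v_\emptyset=1$. We now apply $T_u$ and extract the factors $m_{t'}$ one at a time, using Lemma \ref{lm:decoupling} and (\ref{earlier}). Up to an error of norm $o(1)$, this gives
\[
\Pi_\ell r^A_{\ell,t}=\Pi_\ell\sum_{I\subseteq[\ell]}m_t^{\otimes I^c}\otimes T_uv_I.
\]
For $j\ge1$, the function $v_j$ is symmetric and supported on proper tuples, so $T_u$ acts on it as the $j$-particle exclusion semigroup. By \cite{CLR}, $T_uv_j$ is within $e^{-R}\|v_j\|$ of a function that is constant on proper tuples. That function contributes nothing, by $(\star)$. Using (\ref{vbound}) and $\|m_t\|^2\le e^{-s}$, we obtain
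\[
\limsup\ \max_{A\in\Omega_k}\left\|\Pi_\ell r^A_{\ell,t}-\Pi_\ell m_t^{\otimes\ell}\right\|\le C_{\ell,s}\,e^{-R},
\]
where $C_{\ell,s}$ does not depend on $R$. Let $R\to\infty$ and apply Lemma \ref{lm:tensor} to $m_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profile}]
Let $t=\frac12\trel(\log N+s)$, so that the time in the statement is $2t$. Write $m_t^A$ and $m_t^B$ to indicate the initial state. For fixed $\ell$, we have $\omega_\ell=(\rho(1-\rho))^{-\ell}+o(1)$. By Proposition \ref{pr:factor}, the $\ell$-th term of (\ref{expansion}) is, uniformly in $A$ and $B$,
\[
\frac1{\ell!}\left(\frac{\langle m_t^A,m_t^B\rangle}{\rho(1-\rho)}\right)^\ell+o(1)=\frac{\Phi_{2t}(A,B)^\ell}{\ell!}+o(1).
\]
Since $\liminf\rho>0$, we can choose a fixed multiple $u$ of $\trel$ for which the bracket in (\ref{tail}) is at most $1/2$. Applying (\ref{tail}) with $t-u$ in place of $t$ shows that the $\ell$-th term is $O(2^{-\ell})$, uniformly in $\ell,A,B$. Moreover $|\Phi_{2t}|\le Ne^{-2\gamma t}=e^{-s}$, because $\|\one_A-\rho\|^2=N\rho(1-\rho)$. We may thus sum over $\ell$, which proves (\ref{LLT}).

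Expanding in an eigenbasis of $\bP$ gives
\[
\max_{A,B\in\Omega_k}\left|\Phi_{2t}(A,B)-e^{-s}\Phi_{\trel\log N}(A,B)\right|\le\sup_{x\ge1}N^{1-x}\left|e^{-sx}-e^{-s}\right|\longrightarrow0,
\]
so (\ref{gumbel}) follows by minimizing over $A$ and $B$. We have $\beta\le1$ by the bound on $|\Phi|$ above, and $\beta\ge0$ because $\Phi_t(A,\cdot)$ has mean zero under $\pi$. Finally, suppose that $\liminf\alpha>0$. By Theorem \ref{th:main}, there is a fixed $s$ such that $\sep(\trel(\log N+s))\ge1/2$ for all large $N$. In view of (\ref{gumbel}), this forces $\liminf\beta>0$.
\end{proof}

\end{document}
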